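# The asymptotic number of graphical partitions and of comparable pairs of partitions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $p(n)$ be the number of partitions of $n$. We study three quantities.

- $g(n)$, for even $n$, is the number of partitions of $n$ that are *graphical*, that is, degree sequences of simple graphs.
- $r(n)$ is the probability that $\lambda\preceq\mu$ in dominance order, for independent uniform partitions $\lambda,\mu$ of $n$.
- $m(n)$ is the probability that $x$ is majorised by $y$, for independent uniform probability vectors $x,y\in\mathbb R^n$.

### Previous results

Wilf (1982) conjectured that $g(n)/p(n)\to0$, and Macdonald (1979) asked whether $r(n)\to0$. Erdős and Richmond [ER] proved $\liminf\sqrt n\,g(n)/p(n)\ge\pi/\sqrt6$. Pittel [P1] proved that both probabilities tend to zero, and later bounded them by $\exp(-0.11\log n/\log\log n)$ [P2]. The best upper bounds I know are those of Melczer, Michelen and Mukherjee [MMM]:
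$$g(n)/p(n)=O(n^{-0.00329}),\qquad r(n)=O(n^{-0.00329}).$$
They pose two open problems: are these probabilities of the form $n^{-\alpha+o(1)}$ and $n^{-\beta+o(1)}$, and if so, what are $\alpha$ and $\beta$?

Cunden, Facchi, Florio and Gramegna [CFFG] proved $m(n)\to0$ and predicted from simulations a decay like $n^{-0.41}$. Jain, Kwan and Michelen [JKM] proved $m(n)=O((n/\log n)^{-1/16})$.

### New results

Let $\xi$ be the centred stationary Gaussian process with covariance $(1+|t|/2)e^{-|t|/2}$. Its persistence exponent is
$$\theta=-\lim_{t\to\infty}t^{-1}\log\mathbb P(\xi\ge0\text{ on }[0,t]).$$

**Theorem 1.** *There are constants $c_1,c_2,c_3\in(0,\infty)$ such that*
$$\frac{g(n)}{p(n)}\sim c_1n^{-\theta/2}\quad(n\text{ even}),\qquad r(n)\sim c_2n^{-\theta},\qquad m(n)\sim c_3n^{-1/4-\theta}.$$
*Moreover, $0.144<\theta<0.177$.*

Thus both exponents in [MMM] exist, and $\beta=2\alpha=\theta$. In particular $0.072<\alpha<0.089$, whereas the earlier bounds allowed any value from $0.00329$ to $0.5$. By the Hardy–Ramanujan formula,
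$$g(n)\sim \frac{c_1}{4\sqrt3}\,n^{-1-\theta/2}e^{\pi\sqrt{2n/3}}.$$
The exponent of $m(n)$ lies in $(0.394,0.427)$, in agreement with [CFFG]. We identify $e^{-\theta}$ as the leading eigenvalue of a compact operator, but obtain no closed form for $\theta$ or the $c_i$.

### Method

Our reduction resembles the approach of Bisi, Cunden, Gramegna and Ligabò [BCGL] to random meets and joins. In partial-sum coordinates, majorisation is the pointwise order on concave sequences. Taking second differences removes the concavity constraint, and the partial sums form a second-order Markov chain.

We work with the Legendre transform of the partial sums of the Frobenius coordinates. Its second differences are independent Bernoulli variables, apart from two linear constraints. We handle those by a version of Fristedt's conditioning device [F]. Each problem then becomes a survival problem for a monotone two-dimensional Markov process.

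A discrete version of $\xi$ appears in [MMM]. Obtaining exact survival asymptotics by Gaussian coupling is in the spirit of Denisov and Wachtel [DW]. Removing a barrier by a Cameron–Martin shift follows Aurzada and Dereich [AD].

### Results used

Besides Slepian's inequality, Girsanov's theorem and the classical limit theorems for independent summands, we use the following.

**(T1) Erdős–Gallai criterion** (see [MMM, Lemma 1]). A partition $\lambda$ of an even integer, with conjugate $\lambda'$ and Durfee square of side $d$, is graphical if and only if $\sum_{i\le k}\lambda_i'\ge\sum_{i\le k}(\lambda_i+1)$ for all $k\le d$.

**(T2) Jentzsch's theorem** [Sc, V.6.6]. Consider a compact integral operator on $L^2$ with a.e. positive kernel. Its spectral radius is a positive, algebraically simple eigenvalue, with a.e. positive left and right eigenfunctions. All other eigenvalues have smaller modulus.

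**(T3) Sakhanenko's coupling** [Sa]. For $q>2$, independent centred variables $\zeta_i$ can be coupled with independent centred Gaussians $\gamma_i$ of the same variances so that
$$\mathbb E\max_k\Big|\sum_{i\le k}(\zeta_i-\gamma_i)\Big|^q\le C_q\sum_i\mathbb E|\zeta_i|^q.$$

**(T4) Sinai's theorem** [Si]. For Brownian motion $W$, we have $\mathbb P(1+\int_0^sW\ge0\text{ for all }s\le t)\asymp t^{-1/4}$ as $t\to\infty$.

**(T5) No tangency.** Suppose a $C^1$ Gaussian process on a compact interval has positive variance in the interior and is a.s. nonzero at both endpoints. Then its minimum is a.s. nonzero. Indeed, by Bulinskaya's lemma [AW, Ch. 1], the process and its derivative a.s. have no common interior zero.

**(T6) Full support.** If $\sigma$ is continuous and positive, $\int_0^\cdot\sigma\,dW$ has full support among continuous paths starting at $0$. Conditioned on finitely many continuous linear functionals, it has full support in the corresponding affine subspace, because the conditioned law is its image under a continuous affine projection.

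Vectors are ordered coordinatewise, and "increasing" means nondecreasing for this order.

## 2. The Gaussian process

For $b\ge1/2$, let $G=(x,y)$ solve
$$dG=MG\,dt+e_2\,dW,\qquad M=\begin{pmatrix}-b&1\\0&-1/2\end{pmatrix},\quad e_2=\binom01 .$$
The matrix $e^{Mt}$ has nonnegative entries and norm at most $Ce^{-t/3}$. Put $\mathbb H=\{x>0\}$ and
$$T_t\psi(z)=\mathbb E_z[\psi(G_t);\ x\ge0\text{ on }[0,t]].$$

**Lemma 2.** *There are $\vartheta=\vartheta(b)\ge0$, a function $h$ on $\mathbb R^2$ and a probability measure $\nu$ on $\mathbb H$ such that*
$$e^{\vartheta t}T_t\psi(z)\to h(z)\nu(\psi)\quad\text{uniformly for }|\psi|\le1\text{ and bounded }z,\tag{1}$$
$$T_t1(z)\le C(1+|z|)^{3\vartheta}e^{-\vartheta t}.\tag{2}$$
*The function $h$ is increasing, vanishes on $\{x<0\}$, and is continuous and positive on $\mathbb H$. The measure $\nu$ has an a.e. positive density on $\mathbb H$ and a finite first moment.*

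*Proof.* The transition law is $N(e^{Mt}z,\Sigma_t)$. For $t>0$, the matrix $\Sigma_t$ is positive definite, and it increases to the covariance of the stationary law $\pi$.

In stationarity $(G_0,G_1)$ is a nondegenerate Gaussian vector. Its density relative to $\pi\otimes\pi$ has squared $L^2$ norm $\prod_i(1-\rho_i^2)^{-1}$, where $\rho_i<1$ are the canonical correlations. The kernel of $T_1$ on $L^2(\mathbb H,\pi)$ is this density times the probability that the bridge keeps $x\ge0$. By (T6), that probability is positive for all endpoints in $\mathbb H$. So $T_1$ is Hilbert–Schmidt and (T2) applies.

Write the leading eigenvalue as $e^{-\vartheta}$. Let $h$ be the right eigenfunction, and let $d\nu/d\pi\in L^2(\pi)$ be the left one, normalised by $\nu(1)=\nu(h)=1$. The stated properties of $\nu$ follow. Since $T_t$ commutes with $T_1$, we have $T_th=e^{-\vartheta t}h$. Hence $e^{\vartheta t}T_t\to h\otimes\nu$ in operator norm.

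For $t\ge1$, a Gaussian integral shows that the $\pi$-density of $N(e^{Mt}z,\Sigma_t)$ has $L^2(\pi)$ norm at most $C\exp(C|e^{Mt}z|^2)$. Using this at time $1$ gives (1), with $h$ defined everywhere by $h=e^\vartheta T_1h$. At time $t_z=1+3\log(1+|z|)$ the norm is bounded uniformly in $z$. Ignoring the killing before $t_z$ gives $T_t1(z)\le Ce^{-\vartheta(t-t_z)}$, which is (2).

The function $T_t1$ is increasing, vanishes on $\{x<0\}$, and is continuous on $\mathbb H$ by (T5). These properties pass to $h$ by (1). Positivity of the kernel gives $h>0$ on $\mathbb H$. ∎

The proof shows that $\vartheta(b)$ is the persistence exponent of the stationary process $x$. For $b=1/2$ this process is a multiple of $\xi$, so $\theta=\vartheta(1/2)$.

**Lemma 3.** *We have $\vartheta(3/2)=1/4$ and $0.144<\theta<0.177$.*

*Proof.* For $b=3/2$ and $G_0=(1,0)$, we have $e^{3t/2}x_t=1+\int_0^{e^t-1}\widetilde W$ for a Brownian motion $\widetilde W$. So (T4) and (1) give $\vartheta(3/2)=1/4$.

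For $0<a\le b$, let $\theta(a,b)$ be the persistence exponent of the stationary solution of
$$x''+(a+b)x'+ab\,x=\dot W.$$
Time scaling gives $\theta(a,3a)=a/2$. The correlation function $k_{a,b}(t)$ is the probability that a sum of independent exponentials of rates $a,b$ exceeds $t$. It decreases in $b$, so Slepian's inequality gives $\theta(a,b)\ge a/2$ for $b\ge3a$. From now on fix $ab=1/4$ and put $\gamma=a+b\ge1$.

*Lower bound.* The function $k=k_{a,b}$ satisfies $k(0)=1$, $k'(0)=0$ and
$$k''+k'+k/4=(1-\gamma)k'\ge0.$$
The operator on the left has the nonnegative Green function $te^{-t/2}$, so $k\ge k_{1/2,1/2}$. Taking $b=3a$, Slepian's inequality gives $\theta\ge1/(4\sqrt3)>0.144$.

*Upper bound.* Put $v=x'$. The stationary density is proportional to $e^{-\gamma(v^2+x^2/4)}$. Relative to the law under which $v$ is Brownian, the path has density
$$\exp\Big(-\int(\gamma v+x/4)\,dv-\tfrac12\int(\gamma v+x/4)^2\Big).$$
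Itô's formula therefore gives
$$\mathbb P(x\ge0\text{ on }[0,t])=c_\gamma e^{\gamma t/2}\int e^{-\gamma H-\gamma^2I}\,d\mu_t .$$
Here $H=\frac12(v_0^2+v_t^2)+\frac18(x_0^2+x_t^2)$ and $I=\frac12\int_0^tv^2$. The positive measure $\mu_t$ does not depend on $\gamma$, and $c_\gamma$ does not depend on $t$.

Since $H\ge0$ and the square root is concave, Hölder's inequality shows that the integral is log-convex in $\gamma^2$. Thus $\theta(a,b)+\gamma/2$ is concave in $\gamma^2$. The ratios $b/a=1,3,9$ give $\gamma^2=1,\frac43,\frac{25}9$, and $\frac43=\frac{13}{16}+\frac3{16}\cdot\frac{25}9$. Therefore
$$\frac1{4\sqrt3}+\frac1{\sqrt3}\ \ge\ \frac{13}{16}\Big(\theta+\frac12\Big)+\frac3{16}\Big(\frac1{12}+\frac56\Big),$$
which gives $\theta<0.177$. ∎

## 3. Survival asymptotics for point processes

Fix $b\in\{1/2,3/2\}$, so that $\vartheta=\vartheta(b)\le1/4$. Fix a continuous function $\rho:[0,\infty)\to(0,1]$ with $\rho(s)=1+O(e^{-s})$. Let $L\to\infty$ and put $\varepsilon=2e^{-L-1}$. Let $\Pi^+,\Pi^-$ be independent point processes on $(-\infty,L]$ of one of two types.

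- **(B)** The sites of a grid of mesh $\varepsilon$ are occupied independently. Site $u$ is occupied with probability $\frac\varepsilon2e^u\rho(L-u)(1+O(\varepsilon))$. The error is uniform in $u$ and may differ between the two processes.
- **(P)** Both are Poisson with intensity $\frac12e^u\rho(L-u)\,du$.

Define
$$N(du)=e^{-u/2}(\Pi^+-\Pi^-)(du),\qquad Z(u)=\int_{(-\infty,u]}e^{M(u-v)}e_2\,N(dv).$$
The first coordinate of $Z$ is
$$X(u)=\begin{cases}e^{-u/2}\int(u-v)_+\,(\Pi^+-\Pi^-)(dv),&b=1/2,\\[2pt] e^{-3u/2}\int(e^u-e^v)_+\,(\Pi^+-\Pi^-)(dv),&b=3/2.\end{cases}\tag{3}$$
Let $S[u,v]$ be the event that $X\ge0$ on $[u,v]$, and let $S_u$ be the event that $X\ge0$ on $(-\infty,u]$.

To keep track of linear constraints, fix a continuous $k:[0,\infty)\to\mathbb R^2$ with $|k(s)|\le Ce^{-s/3}$. Let $R$ be $\int k(L-u)e^{-u/2}(\Pi^++\Pi^-)(du)$ minus its mean.

**Proposition 4.** *The measures $e^{\vartheta L}\,\mathbb P((Z(L),R)\in\cdot\,,\ S_L)$ converge weakly to a finite nonzero measure concentrated on $\mathbb H\times\mathbb R^2$.*

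*Proof.* Write $\mathbb P_{u,z}$ for the process restarted from $z$ at time $u$ and driven by $N$. Its path is increasing in $z$. Constants do not depend on $L$.

**Step 0: three elementary facts.**

(a) The noise $N$ has independent increments, with bounded mean and variance per unit time. Hence $\mathbb E|Z(0)|^2\le C$, and $\mathbb E_{u,z}|Z(v)|^2\le C(1+|z|^2)$ for $v\ge u$.

(b) Its jumps have size $e^{-u/2}$. On intervals of fixed length whose left endpoint tends to infinity, the invariance principle therefore approximates $N$ by $\sigma(L-u)\,dW$. Here $\sigma^2=\rho$ in case (P), and $\sigma^2(s)=\rho(s)(1-e^{-1-s}\rho(s))$ in case (B). In both cases $\sigma$ is continuous, positive, and tends to $1$. The Berry–Esseen bound gives, for $0\le u\le L-1$,
$$\sup_z\mathbb P_{u,z}(|X(u+1)|\le\eta)\le C(\eta+e^{-u/2}).\tag{4}$$

(c) For fixed $U$, the restrictions of $\Pi^\pm$ to $(-\infty,U]$ converge to finite Poisson processes of intensity $e^u/2$. By (3), $S_U$ is determined by the signs of $X$ at $U$ and at the points after the first. For a nonempty limiting configuration these values have continuous laws. So $(Z(U),1_{S_U})$ converges in law, and the limit of $X(U)$ has no atom except at $0$.

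**Step 1: coupling in blocks.** Put $d_*=\lfloor L/2\rfloor-1$. For integers $0\le d<d_*$, call $(d,d+1]$ and $(L-d-1,L-d]$ the *blocks of depth $d$*. The central block $(d_*,L-d_*]$ has depth $d_*$ and length less than $4$. Let $u_J$ be the left endpoint of a block $J$.

Fix $K\ge4$ and put $q=4K+4$. Cut a block $J$ of depth $d$ into cells of length $\varepsilon$, with at most one shorter cell. On $J$ we have $u\ge d$ and $L-u\ge d$. Consequently:

- the absolute means of the cell increments of $N$ sum to $O(e^{-d})$;
- each full cell has variance $\varepsilon(1+O(e^{-d}))$;
- the total variation of $N$ on a cell has $q$-th moment at most $C\varepsilon e^{-(q/2-1)d}$, as does the oscillation of a Brownian motion on a cell.

Apply (T3) to the centred increments of the full cells. Rescale the Gaussians to have variance $\varepsilon$, and extend their partial sums to a Brownian motion $W$ on $J$. Then
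$$\Delta_J:=\sup_{u\in J}\big|N((u_J,u])-(W_u-W_{u_J})\big|\quad\text{satisfies}\quad\mathbb E\Delta_J^q\le Ce^{-(q/2-1)d}.$$
Do this independently in all blocks, obtaining a Brownian motion on $[0,L]$.

For a constant $C_0$ chosen in Step 2, set
$$w(u)=e^{-u/4}+e^{-(L-u)/4},\qquad\varphi=C_0\,(w,\ w'+bw).$$
Both coordinates of $\varphi$ are at least $C_0w/4$, and $\varphi'=M\varphi+e_2f$ for a function $f=O(w)$. Call $J$ *good* if
$$\Delta_J\le e^{-d/4}\quad\text{and}\quad\Big|\int_Jf\,dW\Big|\le e^{-d/8}.$$
Since $w\asymp e^{-d/4}$ on $J$, Markov's inequality and the Gaussian tail bound give
$$\mathbb P(J\text{ is bad})\le Ce^{-Kd}.\tag{5}$$

**Step 2: a sandwich.** Let $u_1\le u_2$ be block endpoints. Let $G$ be driven by $W$, with $G(u_1)=Z(u_1)$, and put $G^\pm=G\pm\varphi$. Suppose all blocks in $[u_1,u_2]$ are good. Integration by parts on each block gives
$$|Z(u)-G(u)|\le C\sum_{J:\,u_1\le u_J<u}e^{-(u-u_J)/3}\Delta_J\le C'w(u),$$
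because $w(v)\le e^{|u-v|/4}w(u)$. The constant $C'$ depends only on $b$. With $C_0=4C'$ we obtain
$$G^-\le Z\le G^+\quad\text{on }[u_1,u_2].\tag{6}$$

Let $\mathbb Q^\pm$ have density
$$\Lambda^\pm=\exp\Big(\mp\int_{u_1}^{u_2}f\,dW-\tfrac12\int_{u_1}^{u_2}f^2\Big).$$
Under $\mathbb Q^\pm$, the process $G^\pm$ is the diffusion of Section 2 started from $Z(u_1)\pm\varphi(u_1)$. The blocks remain independent, because $\Lambda^\pm$ factorises over them. Also $\mathbb E(\Lambda^\pm)^2\le C$. If all blocks in $[u_1,u_2]$ are good and have depth at least $U$, then
$$|\log\Lambda^\pm|\le\delta_U:=Ce^{-U/8}.\tag{7}$$

**Step 3: an upper bound of the right order.** We claim that, for all block endpoints $u_1\le u_2$,
$$\mathbb P_{u_1,z}(S[u_1,u_2])\le C(1+|z|)e^{-\vartheta(u_2-u_1)}.\tag{8}$$
For the intersection of $S[u_1,u_2]$ with the event that all its blocks are good, this follows from (2), (6) and (7).

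Call the central block and those before it *left* blocks, and the others *right* blocks. Within $[u_1,u_2]$, let $v_1$ be the end of the last bad left block, or $u_1$ if there is none. Let $v_2$ be the start of the first bad right block, or $u_2$ if there is none. All blocks in $[v_1,v_2]$ are good. The two bad blocks, when present, have depths at least $v_1-u_1-4$ and $u_2-v_2-1$.

Use the all-good bound on $[v_1,v_2]$, independence of blocks, (5), fact (a) and Cauchy–Schwarz. Each fixed value of $(v_1,v_2)$ then contributes at most
$$C(1+|z|)\,e^{-K(v_1-u_1)/2}\,e^{-\vartheta(v_2-v_1)}\,e^{-K(u_2-v_2)}.$$
Summing proves (8). In particular, $\mathbb P(S_u)\le Ce^{-\vartheta u}$ at block endpoints.

**Step 4: tightness.** Let $u$ be a block endpoint. The contribution of an earlier block $J$ to $Z(u)$ has $L^2$ norm at most $Ce^{-(u-u_J)/3}$. It is independent of $S_{u_J}$, which contains $S_u$. The contribution of $(-\infty,0]$ has $L^2$ norm at most $Ce^{-u/3}$. Minkowski's inequality and Step 3 give
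$$\mathbb E[1+|Z(u)|^2;S_u]\le Ce^{-\vartheta u}.\tag{9}$$

Fix an integer $U\ge1$, take $L$ large, and let $R_U$ be the contribution of $(L-U,L]$ to $R$. The same argument in $L^1$, with $1/3-\vartheta\ge1/12$, gives
$$\mathbb E[|R-R_U|;S_L]\le Ce^{-\vartheta L}e^{-U/12}.\tag{10}$$
Applying (4) at time $u-1$ gives, for $u\in\{U,L\}$,
$$\mathbb P(S_u,\ X(u)\le\eta)\le Ce^{-\vartheta u}(\eta+e^{-u/2}).\tag{11}$$
Thus the measures in the proposition are bounded and tight, and every limit point is concentrated on $\mathbb H\times\mathbb R^2$.

**Step 5: convergence.** Let $\psi,\chi:\mathbb R^2\to[0,1]$, with $\psi$ continuous and increasing and $\chi$ Lipschitz. Products of such functions determine finite measures. It therefore suffices to prove convergence of
$$I_L=e^{\vartheta L}\,\mathbb E[\psi(Z(L))\chi(R);S_L].$$
Define
$$\Phi_L(z)=\mathbb E_{L-U,z}[\psi(Z(L))\chi(R_U);S[L-U,L]],$$
$$I_{L,U}=e^{\vartheta L}\,\mathbb E[\Phi_L(Z(L-U));S_{L-U}].$$
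By (10), $|I_L-I_{L,U}|\le Ce^{-U/12}$. The function $\Phi_L$ is increasing and takes values in $[0,1]$. For fixed $U$ it converges pointwise on $\mathbb H$, by (T5) and the joint invariance principle for $(N,R_U)$.

We apply Step 2 on $[U,L-U]$, after bounding the effect of bad blocks. Let $B_d$ be the event that some block of depth $d$ is bad. By (5) and Cauchy–Schwarz, its probability is at most $Ce^{-Kd/2}$ under both $\mathbb P$ and $\mathbb Q^-$. It is independent of the noise in $(d+1,L-d-1]$.

Apply (8), respectively (2), on that inner interval, and use Cauchy–Schwarz for its starting point. For $U\le d\le d_*$, both
$$\mathbb P(B_d\cap S[U,L-U])\quad\text{and}\quad\mathbb Q^-(B_d,\ G^-\in\overline{\mathbb H}\text{ on }[U,L-U])$$
are then at most $Ce^{-Kd/4}e^{-\vartheta(L-2d)}$. For $d=d_*$ no inner interval is needed. The sum over $d\ge U$ is at most $Ce^{-\vartheta L}e^{-KU/8}$.

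Now (6), (7) and the monotonicity of $\Phi_L$ give
$$e^{-\delta_U}I^-_{L,U}-Ce^{-KU/8}\ \le\ I_{L,U}\ \le\ e^{\delta_U}I^+_{L,U}+Ce^{-KU/8},\tag{12}$$
where
$$I^\pm_{L,U}=e^{\vartheta L}\,\mathbb E\big[T_{L-2U}\Phi_L(Z(U)\pm\varphi(U));S_U\big].$$
As $L\to\infty$, we have $\varphi(U)\to C_0e^{-U/4}(1,b-\frac14)$. By Lemma 2 and facts (a) and (c), $I^\pm_{L,U}\to\alpha_U^\pm\beta_U$, where
$$\alpha_U^\pm=\lim_Le^{\vartheta U}\mathbb E[h(Z(U)\pm\varphi(U));S_U],\qquad\beta_U=\lim_Le^{\vartheta U}\nu(\Phi_L).$$
These numbers are bounded in $U$, by (9) and (8) respectively.

Moreover, $\alpha_U^+-\alpha_U^-\to0$ as $U\to\infty$. Indeed, $h$ grows at most linearly. So by (9) and (11), the contribution from outside a large compact subset of $\mathbb H$ is uniformly small for large $U$. Near that compact set, $h$ is uniformly continuous.

Letting $L\to\infty$ and then $U\to\infty$ in (12) shows that $\limsup I_L=\liminf I_L$.

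**Step 6: the limit is nonzero.** Take $\psi=\chi=1$, so that $I_L=I_{L,U}$. Let $z_0=(2,2)$. There are $p_0>0$ and an integer $U_0$ such that
$$\mathbb P_{u,z_0}(S[u,u+1],\ Z(u+1)\ge z_0)\ge p_0\qquad(U_0\le u\le L-1).$$
Otherwise these probabilities would tend to zero along a sequence with $u\to\infty$ and $L-u$ converging in $[1,\infty]$, contradicting (b) and (T6). By monotonicity, the bound holds from every $z\ge z_0$.

By (c), $\mathbb P(S_{U_0},Z(U_0)\ge z_0)$ is bounded below. For this event it suffices that $\Pi^-$ has no point up to $U_0$ and that $\Pi^+$ has enough points in $[U_0-2,U_0-1]$. Hence, for large $U$,
$$\alpha_U^-\ge c\,p_0^U\,h(1,1),\qquad\beta_U\ge p_0^U\,\nu\{z\ge z_0\}.$$
The number $p_0$ does not depend on the coupling, so we may choose $K>16\log(1/p_0)$. For a large fixed $U$, the left side of (12) then has a positive limit. ∎

## 4. Partitions

### 4.1 Coordinates

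Let $\mathcal N=\{\frac12,\frac32,\dots\}$. A partition $\lambda$ of $n$ with Durfee side $d$ has Frobenius coordinates
$$A=\{\lambda_i-i+\tfrac12:i\le d\},\qquad B=\{\lambda_i'-i+\tfrac12:i\le d\}.$$
This is a bijection onto the pairs of finite subsets of $\mathcal N$ satisfying
$$\mathcal E:\qquad|A|=|B|,\qquad\textstyle\sum A+\sum B=n.$$
For a finite set $\mathcal C$, put $F_{\mathcal C}(t)=\sum_{j\in\mathcal C}(j-t)_+$.

**Lemma 5.** *(i) For even $n$, the partition $\lambda$ is graphical if and only if $F_B\ge F_{A+1}$ on $[0,\infty)$.*

*(ii) We have $\lambda\preceq\mu$ if and only if $F_{A^\mu}\ge F_{A^\lambda}$ and $F_{B^\lambda}\ge F_{B^\mu}$ on $[0,\infty)$.*

*Proof.* For a decreasing sequence $(l_i)$ and $F(t)=\sum_i(l_i-t)_+$, we have
$$F(t)=\max_{k\ge0}(l_1+\dots+l_k-kt),\qquad l_1+\dots+l_k=\min_t(F(t)+kt).\tag{13}$$
The minimum is attained at $t=l_k$. Together with (T1), this proves (i).

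For (ii), take $l_i=\lambda_i-i+\frac12$ for all $i\ge1$, and call the resulting function $F^\lambda$. By (13), $\lambda\preceq\mu$ is equivalent to $F^\lambda\le F^\mu$ on $\mathbb R$. The set $\{l_i\}$ equals $A\cup-(\mathcal N\setminus B)$ [M, I.(1.7)]. Hence, for $t\ge0$, we have $F^\lambda(t)=F_A(t)$ and
$$F^\lambda(-t)=\sum_{j\in A}(j+t)+\sum_{j\in\mathcal N\setminus B}(t-j)_+=n+\sum_{j\in\mathcal N}(t-j)_+-F_B(t).$$
This proves (ii). ∎

### 4.2 Large coordinates

Put $\varepsilon=\pi/\sqrt{6n}$. Let $A,B$ be independent random sets, each containing every $j\in\mathcal N$ independently with probability $1/(1+e^{\varepsilon j})$. The probability of a pair is proportional to $e^{-\varepsilon(\sum A+\sum B)}$, so conditioning on $\mathcal E$ gives a uniform partition. Since $\int_0^\infty s(1+e^s)^{-1}ds=\pi^2/12$, the mean of $\sum A+\sum B$ is $n+O(1/\varepsilon)$.

Let $\mathcal C$ be distributed as $A$ or as $A+1$, and put $\eta_j=1_{\mathcal C}(j)-\mathbb P(j\in\mathcal C)$. Define its *outer data* and *inner path* by
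$$\omega_{\mathcal C}=\sqrt\varepsilon\sum_{\varepsilon j\ge1}(1,\varepsilon j)\,\eta_j,\qquad y_{\mathcal C}(s)=\sqrt\varepsilon\sum_{s\le\varepsilon j<1}\eta_j\quad(0\le s\le1).$$
The centred and rescaled size and sum of $\mathcal C$ form the vector
$$\tau_{\mathcal C}=\omega_{\mathcal C}+\Big(y_{\mathcal C}(0),\int_0^1y_{\mathcal C}\Big).$$
By the invariance principle, $y_{\mathcal C}$ converges in law to the process $s\mapsto\int_s^1e^{v/2}(1+e^v)^{-1}dW_v$.

Take two independent such sets $\mathcal C^\pm$, and write $(\omega_1,\omega_2)=\omega_{\mathcal C^+}-\omega_{\mathcal C^-}$. Their inclusion probabilities satisfy
$$\sum_j(1+\varepsilon j)\,\big|\mathbb P(j\in\mathcal C^+)-\mathbb P(j\in\mathcal C^-)\big|=O(1).$$
So for $s\in[0,1]$, with a deterministic uniform error,
$$D(s):=\varepsilon^{3/2}(F_{\mathcal C^+}-F_{\mathcal C^-})(s/\varepsilon)=\omega_2-s\omega_1+\int_s^1(y_{\mathcal C^+}-y_{\mathcal C^-})+O(\sqrt\varepsilon).\tag{14}$$

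Map each element $j\ge1/\varepsilon$ to $u=\log(2/\varepsilon)-\varepsilon j$. This gives point processes of type (B), with $L=\log(2/\varepsilon)-1$ and $\rho(s)=1/(1+e^{-1-s})$. Take $b=1/2$. By (3),
$$S_L=\{F_{\mathcal C^+}\ge F_{\mathcal C^-}\text{ on }[1/\varepsilon,\infty)\}.$$
Also $\sqrt{2/e}\,Z(L)=(\omega_2-\omega_1,\omega_1)+O(\sqrt\varepsilon)$. The choice $k(s)=\sqrt{2/e}\,e^{-s/2}(1,1+s)$ gives $R=\omega_{\mathcal C^+}+\omega_{\mathcal C^-}$. Proposition 4 now yields
$$\varepsilon^{-\theta}\,\mathbb P\big((\omega_{\mathcal C^+},\omega_{\mathcal C^-})\in\cdot\,,\ S_L\big)\to\Gamma,\tag{15}$$
where $\Gamma$ is finite, nonzero and concentrated on $\{\omega_2>\omega_1\}$.

### 4.3 Conditioning

Fix $\kappa\in\{0,1\}$ and put $A'=A+\kappa$. For $v\in\mathbb R^2$, write $\bar v=(-v_1,v_2)$.

**Lemma 6.** *The ratio $\mathbb P(\mathcal E\mid\omega_{A'},\omega_B)/\mathbb P(\mathcal E)$ is uniformly bounded. Along any convergent sequence of attainable outer data:*

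*(i) the ratio has a positive limit, depending only on the limiting data;*

*(ii) given these data and $\mathcal E$, the pair $(y_{A'},y_B)$ converges in law to its Gaussian limit conditioned on*
$$\tau_B+\bar\tau_{A'}=0.\tag{16}$$

*Proof.* The event $\mathcal E$ says that the integer vector
$$V=\sum_{j\in A}(-1,j+\tfrac12)+\sum_{j\in B}(1,j-\tfrac12)$$
equals $(0,n)$. A hat will denote centring followed by scaling the two coordinates by $\varepsilon^{1/2}$ and $\varepsilon^{3/2}$. Then
$$\hat V=\tau_B+\bar\tau_{A'}+O(\varepsilon)(|\tau_B|+|\tau_{A'}|),$$
and the value required by $\mathcal E$ is $O(\sqrt\varepsilon)$.

For a fixed nondegenerate interval $I\subseteq[0,\infty)$, let $V_I$ be the contribution of the elements of $A'$ and $B$ lying in $I/\varepsilon$. By Lindeberg's theorem, $\hat V_I$ has a nondegenerate Gaussian limit, with density $\phi_I$ say. We claim that
$$\sup_{v\in\mathbb Z^2}\big|\varepsilon^{-2}\mathbb P(V_I=v)-\phi_I(\hat v)\big|\to0.\tag{17}$$

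Choose $\ell\asymp1/\varepsilon$ consecutive sites $i+\frac12$ in $I/\varepsilon$, all with $i=O(1/\varepsilon)$. Their inclusion probabilities in $B$ are bounded away from $0$ and $1$. So the characteristic function of $V_I$ at $(s,t)\in[-\pi,\pi]^2$ has modulus at most
$$\exp\Big(-c\sum_i(1-\cos(s+ti))\Big)\le\exp\big(-c'\ell\min\{1,\ s^2+\ell^2t^2\}\big).$$

To check this inequality, choose $\delta>0$ so that $|t|\le\delta/\ell$ implies $|ti|\le1/2$ at all chosen sites. There are three cases.

- If $|t|>\delta/\ell$, use $|\sin(\ell t/2)/\sin(t/2)|\le(1-c)\ell$.
- If $|t|\le\delta/\ell$ and $|s|\ge1$, every summand is bounded below.
- Otherwise the sum is at least $\frac14\sum_i(s+ti)^2\ge c\ell(s^2+\ell^2t^2)$.

Fourier inversion and dominated convergence give (17). Taking $I=[0,1)$ and $I=[0,\infty)$ proves the boundedness and (i).

Given the outer data, $\mathcal E$ has the form $\{V_{[0,1)}=v\}$, with $\hat v$ convergent. Fix $\eta\in(0,1)$. By (17), the conditional law of the sites with $\varepsilon j\in[\eta,1)$ has, relative to their unconditional law, the bounded density
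$$\phi_{[0,\eta)}\big(\hat v-\hat V_{[\eta,1)}\big)\big/\phi_{[0,1)}(\hat v)+o(1).$$
The main term is the corresponding density for the conditioned Gaussian pair. This proves convergence on $[\eta,1]$.

In the same way, the sites with $\varepsilon j<1/2$ have a bounded conditional density. So the oscillation of the paths on $[0,\eta]$ tends to zero in probability as $n\to\infty$ and then $\eta\to0$. This proves (ii). ∎

### 4.4 The formula for $g(n)$

Take $(\mathcal C^+,\mathcal C^-)=(B,A+1)$. By Lemma 5(i),
$$\frac{g(n)}{p(n)}=\mathbb E[\Theta_n;S_L],\qquad\Theta_n=\frac{\mathbb P(\mathcal E,\ D\ge0\text{ on }[0,1]\mid\omega_B,\omega_{A+1})}{\mathbb P(\mathcal E)}.$$
By Lemma 6, $\Theta_n$ is uniformly bounded.

Let the outer data converge to a point with $\omega_2>\omega_1$. By Lemma 6 and (14), the conditioned $D$ converges to a $C^1$ Gaussian process with $D(1)>0$. For $s<1$ its variance is positive, because the integral in (14) is not a linear combination of the path functionals fixed by (16). By (T5), $\Theta_n$ converges to a number $\Theta$ depending only on the limiting data.

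We show that $\Theta>0$. By (T6), it suffices to find continuous paths that vanish at $1$, satisfy (16), and make $D$ positive. Choose their difference so that $D>0$ on $[0,1]$, $D(0)=1$ and $D'(0)=0$. By (14), the last two conditions say that
$$\tau_{\mathcal C^+}-\tau_{\mathcal C^-}=(0,1).\tag{18}$$
The first coordinate of (16) therefore holds. Adding the same path to both inner paths leaves $D$ and (18) unchanged, and a suitable choice makes the second coordinate hold too.

By (15), the extended continuous mapping theorem and boundedness,
$$\varepsilon^{-\theta}g(n)/p(n)\to\int\Theta\,d\Gamma\in(0,\infty).$$
Since $\varepsilon=\pi/\sqrt{6n}$, this is the first formula of Theorem 1.

### 4.5 The formula for $r(n)$

Take four independent sets, with $\kappa=0$, grouped into the pairs $(A^\mu,A^\lambda)$ and $(B^\lambda,B^\mu)$. Let $S_L^{(i)}$ and $D_i$, for $i=1,2$, be their survival events and difference functions. By Lemma 5(ii),
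$$r(n)=\mathbb E\big[\Theta_n';S_L^{(1)}\cap S_L^{(2)}\big],\qquad\Theta_n'=\frac{\mathbb P(\mathcal E_\lambda\cap\mathcal E_\mu,\ D_1,D_2\ge0\text{ on }[0,1]\mid\text{outer data})}{\mathbb P(\mathcal E)^2}.$$

The two pairs are independent. By (15), the law of the outer data on $S_L^{(1)}\cap S_L^{(2)}$, multiplied by $\varepsilon^{-2\theta}$, converges to $\Gamma\otimes\Gamma$. Given the outer data, Lemma 6 applies independently to $\lambda$ and $\mu$. For $s<1$, neither $D_i(s)$ is determined by the constraints. So, exactly as above, $\Theta_n'$ is bounded and converges to a limit $\Theta'$.

For positivity, choose both $D_i$ positive and satisfying (18). Then
$$\tau_{B^\lambda}+\bar\tau_{A^\lambda}=\tau_{B^\mu}+\bar\tau_{A^\mu}.$$
Adding a suitable common path to $y_{A^\lambda}$ and $y_{A^\mu}$ makes both sides zero and leaves the $D_i$ unchanged. Hence $\Theta'>0$ by (T6). So $\varepsilon^{-2\theta}r(n)$ has a finite positive limit, which is the second formula.

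## 5. The simplex

Let $\mathcal C^\pm$ be independent Poisson processes on $(0,\infty)$ with intensity $ne^{-s}ds$. The size and the sum of each have mean $n$. Condition all four quantities to equal $n$, in the sense of densities. The points of each process, divided by $n$, are then the coordinates of a uniform probability vector.

By (13), $m(n)$ is the conditional probability that $D=n^{-1/2}(F_{\mathcal C^+}-F_{\mathcal C^-})$ is nonnegative on $[0,\infty)$. Since the sizes and sums agree, we also have
$$\sqrt n\,D(s)=\sum_{c\in\mathcal C^+}(s-c)_+-\sum_{c\in\mathcal C^-}(s-c)_+.\tag{19}$$

Put $L=\log(2n)-1$. Before conditioning, apply Proposition 4 in case (P) to two independent parts of the configuration.

- **Points $c\ge1$.** Use $u=\log(2n)-c$, $\rho=1$ and $b=1/2$. By (3), survival means $D\ge0$ on $[1,\infty)$. The exponent is $\theta$.
- **Points $c\le1/e$.** Use $u=\log(2nc)$, $\rho(s)=\exp(-e^{-1-s})$ and $b=3/2$. By (3), survival means that the right side of (19) is nonnegative on $[0,1/e]$. The exponent is $1/4$.

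The outer data are now the centred sizes and sums of both processes in these two regions, divided by $\sqrt n$. In each region they are a fixed linear function of $(Z(L),R)$, for $k(s)=e^{-s/2}(1,1+s)$ and $k(s)=e^{-s/2}(1,e^{-1-s})$ respectively. Their law on the two survival events, multiplied by $n^{\theta+1/4}$, therefore converges to a finite nonzero measure. Almost everywhere for this measure, $D(1)>0$ and the value of $D(1/e)$ given by (19) is positive.

The analogue of (17) holds for the size and sum of the points in any fixed interval: $n$ times their joint density is uniformly close to the limiting Gaussian density. Indeed, the size is Poisson with mean proportional to $n$. Given the size, the sum has i.i.d. terms with bounded density and finite variance. So the claim follows from the Poisson local limit theorem and the classical local limit theorem for densities. The empty configuration is an exception, but its probability is exponentially small, also after conditioning, and it can be discarded.

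The proof of Lemma 6 now applies to the centred counting paths on $[1/e,1]$. The density ratio for the conditioning is bounded, and it has a positive limit along convergent outer data. The conditioned $D$ converges on $[1/e,1]$ to a $C^1$ Gaussian process with prescribed values and derivatives at both endpoints, and with positive variance in between.

Both endpoint values are positive. By (T5), the conditional probability that $D\ge0$ on $[1/e,1]$ converges, and by (T6) its limit is positive. Integrating as in Section 4.4 shows that $n^{\theta+1/4}m(n)$ has a finite positive limit. Together with Lemma 3, this proves Theorem 1. ∎

## References

[AD] F. Aurzada, S. Dereich, Universality of the asymptotics of the one-sided exit problem for integrated processes, *Ann. Inst. H. Poincaré Probab. Stat.* 49 (2013).

[AW] J.-M. Azaïs, M. Wschebor, *Level Sets and Extrema of Random Processes and Fields*, Wiley, 2009.

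[BCGL] E. Bisi, F. D. Cunden, G. Gramegna, M. Ligabò, Extreme value statistics for majorisation partial orders, arXiv:2611.23612.

[CFFG] F. D. Cunden, P. Facchi, G. Florio, G. Gramegna, Generic aspects of the resource theory of quantum coherence, *Phys. Rev. A* 103 (2021); arXiv:2010.06533.

[DW] D. Denisov, V. Wachtel, Exit times for integrated random walks, *Ann. Inst. H. Poincaré Probab. Stat.* 51 (2015).

[ER] P. Erdős, L. B. Richmond, On graphical partitions, *Combinatorica* 13 (1993), 57–63.

[F] B. Fristedt, The structure of random partitions of large integers, *Trans. Amer. Math. Soc.* 337 (1993).

[JKM] V. Jain, M. Kwan, M. Michelen, Entangled states are typically incomparable, arXiv:2406.03335.

[M] I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford, 1995.

[MMM] S. Melczer, M. Michelen, S. Mukherjee, Asymptotic bounds on graphical partitions and partition comparability, *Int. Math. Res. Not.* 2021(4), 2842–2860; arXiv:2003.12872.

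[P1] B. Pittel, Confirming two conjectures about the integer partitions, *J. Combin. Theory Ser. A* 88 (1999).

[P2] B. Pittel, Asymptotic joint distribution of the extremities of a random Young diagram and enumeration of graphical partitions, *Adv. Math.* 330 (2018); arXiv:1603.00923.

[Sa] A. I. Sakhanenko, Estimates in an invariance principle, *Trudy Inst. Mat. (Novosibirsk)* 5 (1985). See also I. Waudby-Smith, M. Larsson, A. Ramdas, arXiv:2502.06188, Lemma 5.1.

[Sc] H. H. Schaefer, *Banach Lattices and Positive Operators*, Springer, 1974.

[Si] Ya. G. Sinai, Distribution of some functionals of the integral of a random walk, *Theoret. and Math. Phys.* 90 (1992).
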